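\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbf E}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{Vortices in $SU(2)$, Factorization, and the WZW Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a dense gas of $SU(2)$ vortices on the sphere converges, in the coordinates of triangular factorization, to the $SL(2,\mathbb C)/SU(2)$ Wess-Zumino-Witten measure at level $4$.
\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper takes up the probabilistic question behind \cite{P1}, in two dimensions. The results are Theorems \ref{main} and \ref{sphere} below.

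In \cite{P1} a loop in $SU(2)$ is written as $k_1^*\,\mathrm{diag}(e^{\chi},e^{-\chi})k_2$. Its Toeplitz determinant is then a product, which is Gaussian in $\chi$. The intended application (see \cite{P2}) is that a very rough random loop, viewed through its triangular factorization, should have a computable limiting law, a substitute for Haar measure.

The same question arises for $SU(2)$ connections on $S^2=\mathbb C\cup\{\infty\}$. A generic connection has a global holomorphic frame, and is determined up to gauge equivalence by the Gram matrix $h$ of this frame. Gaw\k{e}dzki and Kupiainen \cite{GK}, and Karabali and Nair \cite{KN}, argued that the fictitious Lebesgue measure on connections becomes the Wess-Zumino-Witten (WZW) measure for $h$ at level $4$, twice the dual Coxeter number. Guillarmou, Kupiainen and Rhodes \cite{GKR} gave a rigorous definition of the WZW measure, and Pickrell \cite{P2} proposed that it is the high temperature limit of the Yang-Mills measure. To our knowledge it has not been obtained as a limit of random gauge fields of any kind. We will obtain it from a gas of vortices.

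Let $\rho$ be a probability measure on $S^2$ with a smooth positive density relative to spherical area. We write $\rho(z)$ for its density relative to Lebesgue measure $dA$. Let $N=2m+1$. Choose points $x_1,..,x_N$ with law $\rho$ and uniformly distributed lines $v_1,..,v_N\subset\mathbb C^2$, all independent. Almost surely there is a $2\times2$ matrix polynomial $g$ of degree $m$, with $\det g\not\equiv0$, such that
$$\mathrm{image}(g(x_j))=v_j,\qquad 2\le j\le N.$$
It is unique up to a constant right factor. The matrix $g/\sqrt{\det g}$ is a holomorphic frame for the flat $SU(2)$ connection with holonomy $-1$ around each of the vortices $x_2,..,x_N$. The line $v_j$ specifies how the bundle is extended over $x_j$. Consider the pointwise triangular factorization
$$h=\frac{g^*g}{|\det g|}=\begin{pmatrix}1&0\\ \bar\gamma&1\end{pmatrix}
\begin{pmatrix}e^{-\phi}&0\\0&e^{\phi}\end{pmatrix}
\begin{pmatrix}1&\gamma\\0&1\end{pmatrix}.$$
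To fix the right factor we require that the first column of $g(x_1)$ lie in $v_1$, that $\int e^{2\phi}d\rho=1$, and that $\int\gamma\,d\rho=0$. This leaves a constant phase in $\gamma$, which we choose uniformly and independently.

Let $X$ be the Gaussian free field on the round sphere. Its covariance is $\Gamma(z,y)=-\log d(z,y)+\mathrm{const}$, where $d(z,y)=|z-y|(1+|z|^2)^{-1/2}(1+|y|^2)^{-1/2}$. Let $M_X=\,:\!e^{\sqrt2X}\!:\rho$ be the associated Gaussian multiplicative chaos.

\begin{theorem}\label{main} As $m\to\infty$, $(x_1,e^{2\phi}\rho,\gamma)$ converges in law, in $S^2\times Prob(S^2)\times W^{-1}(S^2)$, to the following triple $(x,\mu,\gamma_\infty)$.

(a) The point $x$ has law $\rho$ and is independent of $X$, and $\mu$ is the probability measure proportional to $d(\cdot,x)^{-2}M_X$.

(b) Given $(x,\mu)$, $\gamma_\infty$ is the circular complex Gaussian field with $\int\gamma_\infty d\rho=0$ such that, for every smooth $(1,0)$ form $t\,dz$ on $S^2$,
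$$E\Big|\int t\,\db\gamma_\infty\,dA\Big|^2=\frac\pi2\int\frac{|t|^2}{\rho}\,d\mu.$$
\end{theorem}

The first column of $g$ is the rational function interpolating the data. This leads to a statement which does not mention gauge fields.

\begin{theorem}\label{sphere} Let $f=[p:q]$ be the rational function of degree $m$ with $f(x_j)=v_j$, $1\le j\le N$. The probability measure proportional to
$$\frac{\prod_{j=4}^N|z-x_j|^2}{(|p|^2+|q|^2)^2}\,dA$$
converges in law, jointly with $x_1,x_2,x_3$, to the unit area $\sqrt2$-Liouville quantum sphere with these three marked points.
\end{theorem}

\begin{remarks} (a) At level $k$, the measure of \cite{GKR} is built from $\phi=b(c+X)$, where $b=(k-2)^{-1/2}$, and a Gaussian $\gamma$ such that $\db\gamma$ is white noise with intensity proportional to the chaos $e^{2\phi}dA$. Thus Theorem \ref{main} produces $k=4$. The factor $d(\cdot,x)^{-2}$ is the effect of inserting $e^{2\phi(x)}$, which is how our normalization breaks the $SL(2,\mathbb C)$ symmetry.

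(b) Apart from the normalizing constants, the limit of $(e^{2\phi}dA,\gamma)$, given $x$, does not depend on $\rho$. The density of the gas is forgotten.

(c) We do not treat the Yang-Mills measure itself; see Section \ref{conj}. Also, the convergence we prove is that of $e^{2\phi}$ as a measure, and not that of $\phi$ as a distribution.
\end{remarks}

The paper is organized as follows. In Section \ref{interp} we show that, given $f$, the points $x_j$ are determinantal. The weight is random and oscillates on the scale of the spacing between points. Section \ref{apriori} contains the estimates for this weight, and Section \ref{szego} a strong Szeg\H{o} theorem. The diagonal and unipotent factors of $h$ are treated in Sections \ref{diag} and \ref{unip}, respectively.

For a fixed regular potential, the free field limit of a planar determinantal gas is due to \cite{RV} and \cite{AHM}, and the convergence of its characteristic polynomial to chaos is proved in \cite{BDHK}. These results do not apply to our weights. Section \ref{unip} is related in spirit to the martingale limit theorems of \cite{NPS}. For the measures attached to loops see \cite{P2} and \cite{Ba}, and for the opposite, low temperature, limit of the Yang-Mills measure see \cite{DN}.

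\begin{notation} $W^s$ is the $L^2$ Sobolev space. A cap is a ball for the metric $d$. Constants $C$ may depend on $\rho$ and on fixed test functions, but not on $N$, which is always large. A constant $C$ in an exponent is absolute. We write $\xi(t)=\int t\xi\,dA$, and similarly for other densities.
\end{notation}

We use \cite{BP} as a general reference for multiplicative chaos.

\section{Triangular factorization and rational interpolation}\label{interp}

Let $V$ be the space of polynomials of degree less than $N$.

\begin{proposition}\label{det} Almost surely there is a unique rational function $f$ of degree at most $m$ with $f(x_j)=v_j$ for all $j$, and its degree is $m$. Write $f=[\sigma]$, where $\sigma$ is a $\mathbb C^2$ valued polynomial of degree $m$. Given $f$, the law of the points is proportional to
\begin{equation}\label{ens}\prod_{i<j}|x_i-x_j|^2\prod_jd\omega(x_j),\qquad \omega=|\sigma|^{-4}\rho.\end{equation}
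\end{proposition}

\begin{proof} Two solutions coincide, because $\det(\sigma,\tilde\sigma)$ has degree at most $2m$ and $N$ zeros. So, for fixed points, evaluation is an injective algebraic map from the $N$ dimensional variety of functions of degree $m$ to $(\mathbb P^1)^N$. Its image therefore has full measure. The map $\delta\sigma\to\det(\sigma,\delta\sigma)$ identifies the tangent space at $f$ with $V$, and the spherical length of $\delta f(x)$ is $|\det(\sigma,\delta\sigma)(x)|/|\sigma(x)|^2$. Hence the real Jacobian is a function of $f$ times $\prod|x_i-x_j|^2\prod|\sigma(x_j)|^{-4}$.
\end{proof}

Fix $k$, and consider the vector polynomials $s$ of degree at most $m$ with $s(x_j)\in v_j$ for $j\ne k$. This space has dimension at least two, and one more condition leaves only the multiples of $\sigma$. So it has a basis $g_k=(\sigma,\tau_k)$, and $\det g_k$ is a nonzero multiple of $\prod_{j\ne k}(z-x_j)$. The matrix of the Introduction is $g=g_1$.

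For a polynomial or rational function $\Pi$, put
$$W=\det(\sigma,\sigma'),\qquad a=\frac{|W|^2}{|\sigma|^4},\qquad
\nu_\Pi=\frac{|\Pi|^2}{|\sigma|^4},\qquad \xi_\Pi=\frac{\Pi\overline W}{|\sigma|^4}.$$
Then $W\in V$, $a=\partial\db\log|\sigma|^2$, and $\int a\,dA=\pi m$. Since $e^{-\phi}=|\sigma|^2/|\det g|$ and $\gamma=\sigma^*\tau_1/|\sigma|^2$,
\begin{equation}\label{coords}e^{2\phi}=\nu_{\det g},\qquad \db\gamma=\xi_{\det g}.\end{equation}

When polynomials are viewed as sections of line bundles, all of this is covariant under rotations of $S^2$, with $\rho$ rotated as well. We use this to reduce estimates to bounded subsets of $\mathbb C$. We write $\Pi_0=\prod_{j=1}^N(z-x_j)$.

\section{Estimates for the interpolating function}\label{apriori}

\begin{lemma}\label{equi} Fix a disk $B\subset\mathbb C$. Outside an event of probability $O(1/N)$, for every disk $D\subset B$ of radius $s\ge1/N$ and every $\psi\in C^2_c(D)$,
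$$\Big|\int\psi\,a\,dA-\frac\pi2\sum_j\psi(x_j)\Big|\le Cs^2\|\Delta\psi\|_\infty\log N.$$
\end{lemma}

\begin{proof} Let $\nu=\nu_{\Pi_0}$ and $I=\int_B\nu\,dA$. Expanding $\sigma\otimes\sigma/\Pi_0$ in partial fractions gives
$$\nu^{-1/2}\le\sum_i\frac{c_i}{|z-x_i|},\qquad c_i=\frac{|\sigma(x_i)|^2}{|\Pi_0'(x_i)|}.$$
By (\ref{ens}), $c_i^2\int|z-x_i|^{-2}\nu\,d\rho$ is the reciprocal of the density of $x_i$ relative to $\rho$, given $f$ and the other points. So its mean is $1$. With probability $1-O(1/N)$ all these quantities are at most $N^2$, and all $|x_i|\le N$. Then $c_i^2I\le CN^4$, so that both $\nu/I$ and $(\nu/I)^{-1/2}$ have integral at most $CN^3$ over $B$. By Jensen's inequality the average of $|\log(\nu/I)|$ over $D$ is $O(\log N)$. Now use $\Delta\log\nu=4\pi\sum\delta_{x_j}-8a$.
\end{proof}

Let $R=N^{-1/2}\log N$.

\begin{lemma}\label{bubble} (a) With probability tending to one, $a\le N^{11}\rho$ everywhere.

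(b) Uniformly over caps $D$ of radius $2R$, the probability that $a\le N(\log N)^{15}\rho$ on $D$ tends to one.
\end{lemma}

\begin{proof} The leading coefficient of $g_k$ is invertible, so
$$J_k:=g_k'g_k^{-1}=\sum_{i\ne k}\frac{A_{ki}}{z-x_i}.$$
For $i\ne k$, a constant right factor brings $g_k$ to the form $(s_1,(z-x_i)s_2)$, where $s_1(x_i)$ spans $v_i$. Hence $A_{ki}$ is the projection onto the line $[s_2(x_i)]$ along $v_i$. Now $[s_2]$ is the function of degree $m-1$ which interpolates the data with indices other than $i,k$, so it is independent of $v_i$. Given the points, $\|A_{ki}\|^{-2}$ is therefore uniform on $[0,1]$, and $\|A_{ki}\|$ has mean $2$.

Let $Q_z(v)=\det(v,J_k(z)v)$, a quadratic form on $\mathbb C^2$. Since $W=Q_z(\sigma)$, we have $\sqrt a\le\|Q_z\|$ for every $k$. Given $z$, we always take $x_k$ to be the point nearest to $z$. With probability tending to one, $\sum_{k,i}\|A_{ki}\|\le N^3$ and the points are $N^{-2}$ separated. Then $\sqrt a\le2N^5$. Using two charts, we obtain (a).

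For (b) we need a constraint. From $J_ks_1=s_1'$ we see that, as $z\to x_i$, $J_k(z)s_1(x_i)$ tends to $(1-A_{ki})s_1'(x_i)\in v_i$. Therefore, representing $v_i$ by a unit vector,
\begin{equation}\label{constraint}\sum_{j\ne i,k}\frac{\det(v_i,A_{kj}v_i)}{x_i-x_j}=0.\end{equation}
Rotate $D$ into $\{|z|\le3R\}$. With probability tending to one, the point nearest to each $z\in D$ has modulus less than $4R$, the points in $|z|<10R$ are $R/\log^3N$ separated, and at least six points lie in $4R<|z|<5R$. Put
$$S=\sum_{|x_k|<4R}\ \sum_{i\ne k}\frac{R^2\|A_{ki}\|}{(R+|x_i|)^3};\qquad ES\le CN^2R^3=C\sqrt N\log^3N.$$
Let $T(z)$ be the first order Taylor polynomial at $0$ of the part of $Q_z$ coming from $|x_j|\ge10R$. Then $Q_z=T(z)+O(S\log^3N)$ if $z\in D$ and $x_k$ is nearest to $z$. In the same way (\ref{constraint}) gives $T(x_i)(v_i)=O(S\log^3N)$ at the first six points in the annulus. These are six linear conditions on the six coefficients of $T$, as a function of $(z/R,v)$. Their matrix converges in law to that of six linearly independent polynomials evaluated at six independent random points with a density. This is almost surely invertible. Hence $\sup_D\sqrt a/(\sqrt N\log^6N)$ is tight, which proves (b).
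\end{proof}

With probability tending to one, every cap of radius between $R/2$ and $2R$ contains between $C^{-1}\log^2N$ and $C\log^2N$ points. By the two Lemmas, with probability tending to one $f$ is \emph{regular}, meaning that
$$a\le N^{11}\rho,\qquad 1\le\int_Da\,dA\le C\log^2N\quad\text{for all caps $D$ of radius $R$}.$$
From now on, probabilities and expectations are restricted to this event.

Let $\mathcal B$ be the $R$-neighborhood of $\{a>N(\log N)^{15}\rho\}$. Cover $S^2$ by $O(R^{-2})$ caps of radius $R$. Each meets $\mathcal B$ with probability $o(1)$, so
\begin{equation}\label{bad}P(x_1\in\mathcal B)+\frac1NE\int_{\mathcal B}a\,dA\to0.\end{equation}

\section{A strong Szeg\H{o} theorem}\label{szego}

Fix a regular $f$ and a real smooth function $u$ on $S^2$ with $\|u\|_{C^2}\le N^{1/2}$. Let $\omega_u=e^u\omega$, and let $P$ be the orthogonal projection of $L^2(\omega_u)$ onto $V$. We regard $V$ as the holomorphic sections of $\mathcal O(2m)$, and give forms $\alpha\,d\bar z$ the norm $\|\alpha\|^2=\int|\alpha|^2|\sigma|^{-4}e^udA$. Let $\mathcal G\alpha$ be the solution of $\db s=\alpha$ orthogonal to $V$, so that $1-P=\mathcal G\db$. Put $\lambda=N/\log^4N$.

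The next Lemma uses a Schr\"odinger operator, as in \cite{Ch}, and the conjugation argument of \cite{CT}.

\begin{lemma}\label{local} For Lipschitz functions $\eta$ and sets $A,A'\subset S^2$,
$$\|\mathcal G\|\le\lambda^{-1/2},\qquad\|[\eta,P]\|\le C\lambda^{-1/2}\mathrm{Lip}(\eta),\qquad\|[\eta,\mathcal G]\|\le C\lambda^{-1}\mathrm{Lip}(\eta),$$
$$\|1_AP1_{A'}\|\le C\exp(-\sqrt\lambda\,d(A,A')/C).$$
\end{lemma}

\begin{proof} Write $\omega_u=e^{-\Psi}dA$, $\alpha=\rho\beta$, $\nabla\beta=e^\Psi\partial(e^{-\Psi}\beta)$, and $\kappa=|\beta|e^{-\Psi/2}$. Then $\|\alpha\|^2=\int\kappa^2d\rho$, and integration by parts gives
$$\|\db^*\alpha\|^2=\int|\nabla\beta|^2e^{-\Psi}dA=\int(|\db\beta|^2+\partial\db\Psi\,|\beta|^2)e^{-\Psi}dA.$$
Here $\partial\db\Psi=2a+O(N^{1/2}\rho)$, and $|d\kappa|\le(|\nabla\beta|+|\db\beta|)e^{-\Psi/2}$. Adding the two expressions,
$$2\|\db^*\alpha\|^2\ge\int(\tfrac12|d\kappa|^2+2a\kappa^2)dA-CN^{1/2}\|\alpha\|^2.$$
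Let $D$ be a cap of radius $R$. The averages of $\kappa$ on $D$ relative to $\rho$ and to $a\,dA$ differ by at most $CN^{C/p}\sqrt p\,\|d\kappa\|_{L^2(D)}$. This follows from regularity, H\"older's inequality, and the fact that the Sobolev embedding $W^1\subset L^p$ on a disk has norm $O(\sqrt p)$. Taking $p=\log N$,
$$\int_D\kappa^2d\rho\le CR^2\log N\int_D(|d\kappa|^2+a\kappa^2)dA.$$
Summing over a cover, $\|\db^*\alpha\|^2\ge\lambda\|\alpha\|^2$.

Thus $\mathcal D=\db+\db^*$ has kernel $V$ and no other spectrum in $(-\sqrt\lambda,\sqrt\lambda)$, which bounds $\mathcal G$. The operators $P$ and $\mathcal G$ are obtained by integrating $(\zeta-\mathcal D)^{-1}$ and $-\zeta^{-1}(\zeta-\mathcal D)^{-1}$ around $|\zeta|=\sqrt\lambda/2$, where the resolvent has norm at most $2/\sqrt\lambda$. Since $\|[\eta,\mathcal D]\|\le C\,\mathrm{Lip}(\eta)$, the commutator bounds follow. If $\mathrm{Lip}(\eta)$ is a small multiple of $\sqrt\lambda$, a Neumann series gives $\|e^\eta Pe^{-\eta}\|\le C$. Taking $\eta$ proportional to $d(\cdot,A')$ gives the last bound.
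\end{proof}

For a smooth real function $b$ on $S^2$, put
$$Y_0(b)=\sum_jb(x_j)-E\Big[\sum_jb(x_j)\,\Big|\,f\Big],\qquad\mathcal E(b)=\frac1{4\pi}\int|db|^2dA.$$

\begin{theorem}\label{szegothm} In the ensemble (\ref{ens}) with $\omega_u$ in place of $\omega$, the variance of $\sum b(x_j)$ is $\mathcal E(b)+O(N^{-1/3}\|b\|_{C^2}^2)$. Consequently
\begin{equation}\label{laplace}\log E[e^{Y_0(u)}|f]=\tfrac12\mathcal E(u)+O(N^{-1/3}\|u\|^2_{C^2}).\end{equation}
\end{theorem}

\begin{proof} The second statement follows from the first, applied to $\theta u$ for $0\le\theta\le1$, by integrating twice in $\theta$. For the first, assume $\|b\|_{C^2}=1$. The variance is
$$tr(Pb(1-P)bP)=tr(Pb\,\mathcal G\,\db b\,P).$$
By a partition of unity and rotations, we may replace $\db b$ by a bounded $\alpha$ supported in $|y|\le2$. Let $k_y\in V$ be the reproducing kernel, and $G_y=(1-P)\frac1{\pi(z-y)}$ the kernel of $\mathcal G$. We must show that
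\begin{equation}\label{trace}\int\alpha(y)\langle bG_y,k_y\rangle dA(y)=\frac1\pi\int\alpha\,\partial b\,dA+O(N\lambda^{-3/2}).\end{equation}

We need two Hilbert-Schmidt bounds. The commutators of $P$ with the coordinate functions of $S^2\subset\mathbb R^3$ have rank at most $2N$. So by Lemma \ref{local}, the kernel $d(z,y)k_y(z)$ has Hilbert-Schmidt norm $O(\sqrt{N/\lambda})$. Next, $(z-y)G_y(z)$ is a polynomial in $z$ of degree at most $N$. So the operator with kernel $(1+|z|^2)^{-1/2}(z-y)G_y(z)$, $|y|\le4$, has rank at most $N+1$. Its norm is $O(1/\lambda)$: use the commutator of $\mathcal G$ with a truncation of $z$ for $|z|\le5$, and with a cutoff function for $|z|>5$. Hence $d(z,y)G_y(z)$, $|y|\le4$, has Hilbert-Schmidt norm $O(\sqrt N/\lambda)$.

Let $\chi$ be a cutoff which equals $1$ on $|z|\le3$ and is supported in $|z|\le4$. Write
$$b(z)=b(y)+\partial b(y)\chi(z)(z-y)+\db b(y)\chi(z)\overline{(z-y)}+O(d(z,y)^2).$$
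The first term contributes nothing to (\ref{trace}), since $G_y\perp V$. The last contributes $O(N\lambda^{-3/2})$, by Cauchy-Schwarz. For the second, $P=1-\mathcal G\db$ gives
$$\langle\chi(z-y)G_y,k_y\rangle=\frac1\pi-\int G_z(y)\,\db\chi(z)(z-y)G_y(z)\,dA(z).$$
The supports of $\alpha$ and $\db\chi$ are separated, so the integral contributes $O(N/\lambda^2)$. For the third,
$$\langle G_y,\chi(z-y)k_y\rangle=\langle G_y,\mathcal G((z-y)\db\chi\,k_y)\rangle.$$
After integration in $y$ this is a sum of two traces $tr(\mathcal G\alpha_1P\alpha_2\mathcal G^*)$, where $\alpha_1,\alpha_2$ are bounded and have separated supports. Each is $O(N\lambda^{-3/2})$ by Lemma \ref{local}.
\end{proof}

\section{The diagonal factor}\label{diag}

It is convenient to remove two points. From now on
$$\Pi=\prod_{j=3}^N(z-x_j),\quad \nu=\nu_\Pi,\quad\xi=\xi_\Pi,\quad Y=Y_0-\delta_{x_1}-\delta_{x_2},$$
$$w=(1+|z|^2)|\Pi|^2\omega,\qquad Z=\iint d(y,y')^2dw(y)dw(y').$$
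These are functions of $(f,\Pi)$. By (\ref{ens}), given $(f,\Pi)$, the pair $(x_1,x_2)$ has law $d^2\,w\otimes w/Z$. Put $\EE[F]=E[F/Z]$. Then, for $F$ which may also depend on $(f,\Pi)$,
\begin{equation}\label{palm}\EE\iint F(y,y')\,dw(y)dw(y')=E\,\frac{F(x_1,x_2)}{d(x_1,x_2)^2}.\end{equation}
On the right we can use the fact that, without conditioning, the points are independent.

Let $r_0$ be a power of $2$ comparable to $N^{-\epsilon}$, where $0<\epsilon<1/12$ is a small absolute constant, fixed in Section \ref{unip}. For $c\in S^2$ and $r_0\le r\le1/2$, put $L=\log(1/r)$. Choose a smooth function $u_{c,r}=-\log(d(\cdot,c)+r)+O(1)$ with
$$u_{c,r}=L\ \text{ on }\{d(\cdot,c)\le4r\},\qquad\mathcal E(u_{c,r})=L/2+O(1),\qquad\|u_{c,r}\|_{C^2}\le Cr^{-2}.$$
By (\ref{laplace}),
\begin{equation}\label{tilt}E[e^{\theta Y_0(u_{c,r})}|f]\le Ce^{\theta^2L/4},\qquad|\theta|\le1.\end{equation}
We use this to remove points which are too thick, following the idea of \cite{Be}.

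\begin{lemma}\label{thick} (a) $\EE\,w(S^2)^2\le C\log N$.

(b) For each dyadic $\delta\in[r_0,1/2]$ there is a set $T_\delta$, determined by $(f,\Pi)$, such that, uniformly in $\delta$,
$$P(x_1\in T_\delta)+\EE\,w\otimes w\{y,y'\notin T_\delta,\ d(y,y')\le2\delta\}\le C\delta^{1/32}+o(1).$$
\end{lemma}

\begin{proof} Suppose that $a\le s^{-2}\rho$ on the $s$-neighborhood of a set $A$ determined by $f$. We have $\Delta\log(dw/d\rho)\ge-8a$. So on a cap of radius $s$ about $y\in A$, $dw/d\rho$ is comparable to a subharmonic function, and
$$\frac{dw}{d\rho}(y)\le Cs^{-2}w\{s/2<d(\cdot,y)<s\}.$$
For $s'\le s/4$, this and (\ref{palm}) give
\begin{equation}\label{near}\EE\,w\otimes w\{y\in A,\ d\le s'\}\le C(s'/s)^2\,\EE\,w\otimes w\{s/4<d<2s\}\le C(s'/s)^2.\end{equation}
For (a), take $A=S^2$ and $s=N^{-6}$, and apply (\ref{palm}) to the pairs with $d>s/4$.

For each dyadic $r$ fix an $r$-net in $S^2$ with $O(r^{-2})$ points. Call a point $c$ of this net thick if $Y(u_{c,r})<-3L/2$. Let $T_\delta$ be the union of $\mathcal B$ and the caps of radius $r$ about thick points, for $r_0\le r\le\delta$.

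Suppose that $x_1$ lies in such a cap. Either $d(x_1,x_2)<r^{1/4}$, which has probability $O(r^{1/2})$, or $Y_0(u_{c,r})<-L/4+C$. For given $c$ the latter has probability $O(r^{1/16})$, by (\ref{tilt}). By symmetry we may replace the indicator of $d(x_1,c)\le r$ by the fraction of the points in this cap, which has $L^2$ norm $O(r^2)$. By Cauchy-Schwarz the scale $r$ contributes $O(r^{1/32})$. With (\ref{bad}), this bounds $P(x_1\in T_\delta)$.

In the second term, pairs with $d\le N^{-3/4}$ contribute $o(1)$, by (\ref{near}) with $A=S^2\setminus\mathcal B$ and $s=N^{-2/3}$. Consider the pairs with $s<d\le2s$, where $s\in[N^{-3/4}/2,\delta]$ is dyadic, and let $r=\max(s,r_0)$. Apply (\ref{palm}). If $x_1\notin T_\delta$ is within $r$ of the net point $c$, and $d(x_1,x_2)\le2s$, then $Y_0(u_{c,r})=Y(u_{c,r})+2L\ge L/2$. This has probability $O(r^{1/4})$. By symmetry the contribution of $c$ is at most $E[U;\,Y_0(u_{c,r})\ge L/2]$, where
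$$U=\frac{\#\{i\ne j:\ d(x_i,c)\le r,\ d(x_i,x_j)\le2s\}}{N(N-1)s^2}.$$
By independence $EU^2\le C(r^4+r^2/N+r^2/(Ns)^2)\le Cr^4$. So this scale contributes $O(r^{1/8})$, and the sum over $s$ is $O(\delta^{1/8}+r_0^{1/8}\log N)$.
\end{proof}

We recall the following facts \cite{BP}. The measure $M_X$ is a function of $X$, and it is finite, nonatomic and of full support. Let $x_1,x_2$ have law $\rho$, independently of each other and of $X$, and let $X'=X+\sqrt2\,\Gamma(\cdot,x_1)+\sqrt2\,\Gamma(\cdot,x_2)$. By the Girsanov formula, applied twice, the law of $(X',x_1,x_2)$ is proportional to $d(x_1,x_2)^2M_X(dx_1)M_X(dx_2)P(dX)$, and $M_{X'}$ is proportional to $d(\cdot,x_1)^{-2}d(\cdot,x_2)^{-2}M_X$. Let $\tilde w$ be $M_{X'}$, normalized to have mass one.

\begin{theorem}\label{chaos} The quadruple $(Y_0,x_1,x_2,w/w(S^2))$ converges in law to $(\frac{\sqrt2}{4\pi}\Delta X,x_1,x_2,\tilde w)$. In the limit, $\tilde w$ is a function of $Y$.
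\end{theorem}

\begin{proof} By Theorem \ref{szegothm}, $Y_0$ is tight in some $W^{-k}$ and converges to the Gaussian field with variance $\mathcal E$. This field is $\frac{\sqrt2}{4\pi}\Delta X$. By symmetry and the law of large numbers, $(x_1,x_2)$ is asymptotically independent of $Y_0$. In the limit $Y$ differs from $\frac{\sqrt2}{4\pi}\Delta X'$ by a fixed multiple of spherical area. So $Y$ and $X'$ determine each other.

Pass to a subsequence along which $w/w(S^2)$ also converges, jointly, to some $w_\infty$. We claim that $w_\infty$ has no atoms. Rescale $w$ so that $Z=1$; then $w(S^2)\ge1$. By Lemma \ref{thick}, if $\delta_1$ is small, then with probability close to one the set $T=T_{\delta_1}$ satisfies
$$P(x_1\in T|f,\Pi)\le\tfrac14,\qquad w\otimes w\{y,y'\notin T,\ d\le2\delta_1\}\le\tfrac1{100}.$$
In this case $w(S^2\setminus T)^2\ge1/2$, while a cap of radius $\delta_1$ carries at most $1/10$ of this mass. So $\int d(y,\cdot)^2dw\ge\delta_1^2/2$ for all $y$. Hence, for every $\delta$,
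$$w(T_\delta)\le2\delta_1^{-2}P(x_1\in T_\delta|f,\Pi).$$
By Lemma \ref{thick} again, the largest mass of a cap of radius $\delta$ tends to zero in probability, as $N\to\infty$ and then $\delta\to0$. This proves the claim.

In particular $Z(w_\infty)>0$, so the conditional law of $(x_1,x_2)$ passes to the limit. We now have two expressions for the law of this pair given $Y$. Neither $w_\infty\otimes w_\infty$ nor $\tilde w\otimes\tilde w$ charges the diagonal, so we can divide both by $d^2$:
$$E\Big[\frac{w_\infty\otimes w_\infty}{Z(w_\infty)}\,\Big|\,Y\Big]=\frac{\tilde w\otimes\tilde w}{Z(\tilde w)}.$$
Apply this to $b\otimes b$, where $b=\psi-\int\psi\,d\tilde w$ and $\psi$ is real and continuous. The right side vanishes, hence $\int b\,dw_\infty=0$ almost surely. Thus $w_\infty=\tilde w$.
\end{proof}

The last step should be compared with the characterization of chaos by its Girsanov shift in \cite{Sh}. Here we did not know in advance that $w_\infty$ is a function of the field.

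\section{The unipotent factor, and proof of Theorems \ref{main} and \ref{sphere}}\label{unip}

\begin{theorem}\label{noise} Multiply $\Pi$ by a constant so that $w(S^2)=1$, and by an independent uniform phase. Then $\xi$ converges in law in $W^{-2}_{loc}(\mathbb C)$, jointly with the variables in Theorem \ref{chaos}. Given these variables, the limit is circular complex white noise with intensity $\frac\pi2\nu$, where $\nu=\tilde w/((1+|z|^2)\rho)$.
\end{theorem}

We will prove a Gaussian integration by parts formula, as in Stein's method. Fix $t\in C_c^\infty(B)$, where $B$ is a disk. Fix smooth nonzero $\psi_1,\psi_2\ge0$, with compact supports disjoint from each other and from $\overline B$. Put
$$\psi=\psi_1+\psi_2,\qquad n_i=\int\psi_i|\Pi|^2d\omega,\qquad n=n_1+n_2.$$
Let $r=r_0$, let $c$ range over the points of a lattice of mesh $r$ near $B$, and write $u_c=u_{c,r}$. Multiplying $t$ by cutoff functions, we write
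$$t=\sum_ct_c,\qquad t=t_c'+t_c''.$$
Here $t_c$ is supported in $|z-c|\le r$, $t_c'$ is supported in $|z-c|\le4r$, $t_c''$ vanishes on $|z-c|\le3r$, and all have $C^k$ norm $O(r^{-k})$.

We begin with two moment formulas. Let $u$ and $P$ be as in Section \ref{szego}, and let $K_u=E[e^{Y_0(u)}|f]$. Given $f$, $\EE$ is integration against (\ref{ens}) for $N-2$ points, divided by the partition function for $N$ points. Inserting $e^{Y(u)}$ replaces $\omega$ by $\omega_u$ and multiplies by $K_u$. Also $(z-z')\Pi(z)\Pi(z')$, times the Vandermonde determinant of $x_3,..,x_N$, is the Vandermonde determinant in $N$ variables, which spans $\Lambda^NV$.

Let $I(S)=\iint S(z,z')\xi(z)\xi(z')\,dA\,dA$, where $S$ is bounded and supported in $B\times B$, away from the diagonal. Then $I(S)$ is the inner product, in $L^2(\omega_u\otimes\omega_u)$, of $(z-z')\Pi(z)\Pi(z')$ with
$$\hat S=\frac{\overline{S(z,z')}\,W(z)W(z')e^{-u(z)-u(z')}}{\overline{(z-z')}\,\rho(z)\rho(z')}.$$
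The partial trace, onto two factors, of the projection onto $\Lambda^NV$ is $\binom N2^{-1}P^{(2)}$, where $P^{(2)}$ is the projection onto $\Lambda^2V$. Hence
\begin{equation}\label{two}\EE[I(S)\overline{I(S')}e^{Y(u)}|f]=K_u\tbinom N2^{-1}\langle P^{(2)}\hat S',\hat S\rangle.\end{equation}
Next fix the variable $z'$ in the support of $\psi$. What remains is antisymmetric in $N-1$ variables, so contraction with a unit vector in one variable divides its squared norm by at least $N-1$. Integrating over $z'$, we obtain, for bounded $s$ supported in $B$,
\begin{equation}\label{one}\EE[n|\xi(s)|^2e^{Y(u)}|f]\le\frac{CK_u}N\sup(\psi e^{-u})\int|s|^2e^{-u}a\,dA.\end{equation}

\begin{lemma}\label{lind} Let $\Xi_c=|\xi(t_c)|^2+|\xi(t_c')|^2+\nu(|t_c|)$.

(a) If $0\le\delta_c\le1$ and $\sum_c\EE[n^2\delta_c^2]\le C$, then $\sum_c\EE[n\,\Xi_c\delta_c]\to0$.

(b) $\EE\,[n\,|\sum_c\xi(t_c)\xi(t_c')|\,]\to0$.
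\end{lemma}

\begin{proof} For (a) it suffices, by Cauchy-Schwarz, to bound $\Xi_c$ by $\Xi_c'+\Xi_c''$, where $\sum\EE[n\,\Xi_c']\to0$ and $\sum\EE[(\Xi_c'')^2]\to0$. For $\nu(|t_c|)$, split the integral into the parts on and off $T_{r_0}$, and use (\ref{palm}) and Lemma \ref{thick}(b).

Let $s_c,s_c'$ be the restrictions of $t_c,t_c'$ to the complement of $\mathcal B$. By (\ref{one}) and (\ref{bad}), we may use these in place of $t_c,t_c'$, in both (a) and (b). Let $\zeta_c=|\xi(s_c)|^2+|\xi(s_c')|^2$. Let $\chi_c$ be the standard normal distribution function, evaluated at $(Y(u_c)+3L/2)/\sqrt L$. Then
$$1-\chi_c\le e^{-Y(u_c)/3-L/2+L/18},\qquad\chi_c\le e^{Y(u_c)/3+L/2+L/18}.$$
By (\ref{tilt}), and (\ref{one}) with $u=-u_c/3$,
\begin{equation}\label{first}\sum_c\EE[n\,\zeta_c(1-\chi_c)]\le Cr^{1/12}.\end{equation}
In a product of two factors chosen from $\xi(s_c),\xi(s_c')$, the region $|z-z'|<N^{-10}$ contributes $O(N^{-10}w(S^2))$, because $|\xi|^2=a\nu$. This is negligible, by Lemma \ref{thick}(a). To the rest apply (\ref{two}) with $u=u_c/3$. Off $\mathcal B$ we have $a\le CN\log^{15}N$, so $\|\hat S\|^2\le Ce^{-2L/3}N^2r^2\log^{31}N$. Therefore
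\begin{equation}\label{second}\sum_c\EE[\zeta_c^2\chi_c]\le Cr^{1/12}\log^{31}N.\end{equation}
This proves (a).

Let $I_c$ be $\xi(s_c)\xi(s_c')$ with the region $|z-z'|<N^{-10}$ removed. In view of (\ref{first}) and $\EE n^2\le C\log N$, (b) will follow from $\EE|\sum\chi_cI_c|^2=o(1/\log N)$. The terms with $|c-c'|\le9r$ are covered by (\ref{second}). For the others consider the entire function
$$\Theta(\theta,\theta')=\EE[I_c\overline{I_{c'}}\,e^{\theta Y(u_c)+\theta'Y(u_{c'})}].$$
By Cauchy-Schwarz and (\ref{two}), $|\Theta|\le N^C$ when $|\mathrm{Re}\,\theta|,|\mathrm{Re}\,\theta'|\le1$. For real $\theta,\theta'\in[-1,1]$, (\ref{two}) and the last bound of Lemma \ref{local} give $|\Theta|\le\exp(-N^{1/3})$. By the two constants theorem, applied in each variable, $\Theta=O(N^{-k})$ for every $k$, uniformly on compact subsets of the product of the open strips. Now
$$\chi_c=\frac1{2\pi i}\int_{\mathrm{Re}\,\theta=1/2}e^{\theta(Y(u_c)+3L/2)+\theta^2L/2}\,\frac{d\theta}\theta.$$
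Insert this for $\chi_c$ and $\chi_{c'}$. Since $L\sim\epsilon\log N$, the region where an imaginary part exceeds a constant $A$ contributes $O(N^{C-\epsilon A^2/2})$. Thus $\EE[\chi_c\chi_{c'}I_c\overline{I_{c'}}]=O(N^{-k})$ for every $k$, which proves (b).
\end{proof}

Consider a functional $H(\Pi)$ which is also defined for $\Pi=Q/(z-y)$, where $Q$ is monic of degree $N-1$ and $|y-c|\le r$. Call $H$ \emph{smooth at} $c$ if $y\to H(Q/(z-y))$ has $C^6$ norm $O(r^{-C})$, uniformly in $f$ and $Q$.

\begin{lemma}\label{ibp} If $H$ is smooth at $c$, and $s=t_c'$ or $s=t_c''$, then
$$\EE[nH\,\overline{\xi(t_c)}\,\xi(s)]=\frac\pi2\,\EE[nH\,\nu(\bar t_cs)]+O(r^{-C}N^{-1/3}).$$
\end{lemma}

\begin{proof} For $\Phi\in C_c^6(B\times B)$ put
$$\mathcal K(\Phi)=\frac1N\sum_i\frac{W(x_i)}{\Pi_0'(x_i)}\int\Phi(x_i,z)\frac{\xi_{\Pi_0}(z)}{z-x_i}\,dA,\qquad\mathcal K'(\Phi)=\frac1N\sum_i\Phi(x_i,x_i).$$
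We have $\bar\xi\,dA=\frac W{\rho\Pi}|\Pi|^2d\omega$ and $\Pi(x_1)=\Pi_0'(x_1)/(x_1-x_2)$. So, by (\ref{palm}) and symmetry, the two expectations in the Lemma are $E\frac1{N-1}\sum_j\psi(x_j)\mathcal K(\Phi_j)$ and $E\frac1{N-1}\sum_j\psi(x_j)\mathcal K'(\Phi_j)$, where
$$\Phi_j(y,z)=\frac{\bar t_c(y)\,s(z)}{\rho(y)\overline{(y-x_j)}(z-x_j)}\,H\Big(\frac{\Pi_0}{(\cdot-y)(\cdot-x_j)}\Big).$$
The $\Phi_j$ are random, but their $C^6$ norms are $O(r^{-C})$ when $\psi(x_j)\ne0$. It therefore suffices to prove that
\begin{equation}\label{sup}E\sup_{\|\Phi\|_{C^6}\le1}|\mathcal K(\Phi)-\tfrac\pi2\mathcal K'(\Phi)|\le CN^{-1/3}.\end{equation}
By Lemma \ref{equi} we may replace $\frac\pi2\mathcal K'(\Phi)$ by $\frac1N\int\Phi(z,z)a\,dA$.

First let $\Phi=\eta_1(y)\eta_2(z)$ be fixed. Put $h_1=\eta_1W$ and $h_2=\bar\eta_2W/\rho$. Let $\mathcal I$ be Lagrange interpolation at $x_1,..,x_N$, and take $u=0$. The difference to be estimated is
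$$\tfrac1N\langle(\mathcal I-1)h_1,h_2\rangle=\tfrac1N\langle(\mathcal I-1)(1-P)h_1,h_2\rangle.$$
As observed in \cite{EZ}, $E[|\langle\mathcal Ih,p_1\rangle|^2|f]\le\|h\|^2$ for any $h$ and any unit vector $p_1\in V$. Indeed, complete $p_1$ to an orthonormal basis. By Cramer's rule $\langle\mathcal Ih,p_1\rangle$ is the ratio of the determinants of $h,p_2,..,p_N$ and $p_1,..,p_N$ at the points. Its second moment is thus the Gram determinant of $h,p_2,..,p_N$.

Since $W\in V$, Lemma \ref{local} gives $\|(1-P)h_1\|\le C\sqrt{N/\lambda}\,\|\eta_1\|_{C^1}$. Also $\|h_2\|\le C\sqrt N\|\eta_2\|_\infty$. So the difference has mean modulus at most $C\lambda^{-1/2}\|\eta_1\|_{C^1}\|\eta_2\|_\infty$. Now expand a general $\Phi$ in a Fourier series, multiplied by fixed cutoffs in $y$ and $z$. Its coefficients are $O((1+|k|)^{-6})$, and $\sum_{k\in\mathbb Z^4}(1+|k|)^{-5}<\infty$. This gives (\ref{sup}).
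\end{proof}

We choose $\epsilon$ so small that, for the functionals used below, the errors in Lemma \ref{ibp} summed over $c$ tend to zero.

\begin{proof}[Proof of Theorem \ref{noise}] Fix $\theta>0$ and a smooth real function $b$. Put
$$F(\zeta)=\zeta e^{-\theta|\zeta|^2/n},\qquad H_0=\frac{n_1n_2}{n^2}e^{iY(b)},\qquad
\beta_c=\frac{r^4}n\int_{|y'-c|=2r}\Big|\xi\Big(\frac{t_c''}{z-y'}\Big)\Big|^2|dy'|.$$
By (\ref{one}), $\sum\EE[n^2\beta_c]\le Cr$, and $\delta_c=\min(1,|\xi(t_c')|/\sqrt n+\sqrt{\beta_c})$ satisfies the hypothesis of Lemma \ref{lind}(a).

We claim that $H_0e^{-\beta_c}\varphi(\xi(t_c'')/\sqrt n)$ is smooth at $c$, for any Schwartz function $\varphi$. Here $Y$ counts a pole as a negative point. For $\Pi=Q/(z-y)$, the function $\kappa(y)=\xi(t_c'')$ is holomorphic in $|y-c|<3r$, and
$$\xi\Big(\frac{t_c''}{z-y'}\Big)=\frac{\kappa(y)-\kappa(y')}{y-y'}.$$
By Cauchy's formula, the derivatives of $\kappa$ of orders $1$ to $6$ are $O(r^{-C}\sqrt{n\beta_c})$. Those of $n_i$ are $O(n_i)$, and so those of $\beta_c$ are $O(r^{-C}\beta_c)$. Powers of $\beta_c$ and of $\kappa/\sqrt n$ are absorbed by $e^{-\beta_c}$ and by $\varphi$. This proves the claim.

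By Taylor's formula,
$$F(\xi(t))=F(\xi(t_c''))+e^{-\beta_c}\partial F(\xi(t_c''))\,\xi(t_c')+\db F(\xi(t))\,\overline{\xi(t_c')}+O(\delta_c|\xi(t_c')|).$$
Multiply by $nH_0\overline{\xi(t_c)}$, sum over $c$, and apply $\EE$. The last two terms tend to zero by Lemma \ref{lind}, since $\db F$ is bounded. In the first term we may insert $e^{-\beta_c}$, with an error at most $C\sum\EE[n^{3/2}|\xi(t_c)|\sqrt{\beta_c}]\le C\sqrt r$. It then tends to zero by Lemma \ref{ibp}, because $\bar t_ct_c''=0$. To the second term we apply Lemma \ref{ibp}, and then use Lemma \ref{lind}(a) to replace $e^{-\beta_c}\partial F(\xi(t_c''))$ by $\partial F(\xi(t))$. The result is
$$\EE\Big[nH_0\Big(\overline{\xi(t)}F(\xi(t))-\frac\pi2\nu(|t|^2)\,\partial F(\xi(t))\Big)\Big]\to0.$$
In terms of $p=|\xi(t)|^2/n$ and $q=\frac\pi2\nu(|t|^2)/n$, this says that
\begin{equation}\label{stein}E\Big[\frac{n_1n_2}Z\,e^{iY(b)}e^{-\theta p}\big(p-q(1-\theta p)\big)\Big]\to0.\end{equation}
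The integrand is bounded, because the supports of $\psi_1,\psi_2,t$ are separated.

Now normalize $\Pi$ as in the statement. Then $Z\le1$, and $n$ has a positive limit in law. By (\ref{one}), $E[n|\xi(s)|^2]\le C\|s\|^2_\infty$. Summing over Fourier modes shows that $\xi$ is tight in $W^{-2}_{loc}$. Pass to a joint limit along a subsequence. In the limit, $q$ and $n_1n_2/Z>0$ are functions of $Y$, by Theorem \ref{chaos}. Since $b$ is arbitrary, (\ref{stein}) shows that $\Lambda(\theta)=E[e^{-\theta p}|Y]$ satisfies
$$(1+q\theta)\Lambda'=-q\Lambda,\qquad\Lambda(0)=1.$$
So $\Lambda=(1+q\theta)^{-1}$. Given $Y$, the variable $|\xi(t)|^2$ is thus exponential with mean $\frac\pi2\nu(|t|^2)$, and the phase of $\xi(t)$ is uniform and independent. As $t$ is arbitrary, $\xi$ is the asserted white noise, given $Y$.

Finally, the law of $(x_1,x_2)$ given $(Y,\tilde w,\xi)$ is $d^2\,\tilde w\otimes\tilde w/Z$, as it is before the limit. So $\xi$ and $(x_1,x_2)$ are independent given $Y$. This completes the proof.
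\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] The form $\xi\,d\bar z$ is defined on all of $S^2$, with values in $\mathcal O(-1)$. Theorem \ref{noise}, applied after a rotation, shows that it is tight near $\infty$. It also shows that any limit is white noise there, with a nonatomic intensity, so the limit has no part supported at $\infty$. Hence the convergence holds in $W^{-2}(S^2)$.

Now $\det g$ is proportional to $(z-x_2)\Pi$. By (\ref{coords}), $e^{2\phi}\rho$ is proportional to $d(\cdot,x_2)^2w$, and $\db\gamma$ is the corresponding multiple of $(z-x_2)\xi$. In the limit $d(\cdot,x_2)^2\tilde w$ is proportional to $d(\cdot,x_1)^{-2}M_X$. Since $\gamma\in W^{-1}$ depends continuously on $\db\gamma\in W^{-2}$, the Theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}] The measure in question is proportional to $d(\cdot,x_3)^{-2}w$, divided by the smooth positive function $(1+|z|^2)^2\rho$. The point $x_3$ is asymptotically independent of $(Y_0,x_1,x_2)$. So Theorem \ref{chaos} gives convergence, up to a constant factor, away from $x_3$. In particular a small cap about $x_1$ carries a small fraction of the mass, in probability. By symmetry the same holds at $x_3$. The limit is therefore the normalization of
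$$\prod_{i=1}^3d(\cdot,x_i)^{-2}:\!e^{\sqrt2X}\!:(1+|z|^2)^{-2}dA.$$
In \cite{DKRV} the unit area sphere with parameter $\sqrt2$ and three insertions of weight $\sqrt2$ is this normalized measure, with its law weighted by the total mass to the power $(2Q-3\sqrt2)/\sqrt2$, where $Q=2/\sqrt2+\sqrt2/2$. This power is zero. (For the equivalence with the definition of Duplantier, Miller and Sheffield, see \cite{AHS}.)
\end{proof}

\section{A Conjectural Generalization}\label{conj}

The holonomy $-1$ was used to make $g$ a polynomial, and hence to obtain Proposition \ref{det}. The limit shows no trace of this choice, and it is the one predicted for Lebesgue measure on all connections. This supports the following form of the proposal in \cite{P2}.

\begin{conjecture} Theorem \ref{main} remains true if the vortex gas is replaced by the $SU(2)$ Yang-Mills measure on $S^2$, and the limit $m\to\infty$ by the limit of infinite temperature.
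\end{conjecture}

A proof along the present lines would have to show that inserting a few vortices hardly changes the Yang-Mills measure at high temperature. It would also need substitutes for Lemma \ref{bubble} and Theorem \ref{szegothm}. We have not established these.

\end{document}
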